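\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{rema}[theo]{Remark}
\def\AA{\mathbb{A}}\def\FF{\mathbb{F}}\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\Oo{\mathcal{O}}\def\Hh{\mathcal{H}}\def\Ff{\mathcal{F}}\def\Ee{\mathcal{E}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Hom{\mathrm{Hom}}
\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}\def\w{\varpi}\def\e{\varepsilon}

\title{On modular reciprocity for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a power of an odd prime $\ell$ and let $k$ be any number field containing the $N$th roots of unity. We study the Hecke operators on the mod $N$ cohomology of $\GL_n$, or of any split reductive group, over $k$. We show that every polynomial relation between them can be differentiated, and that the result is a linear relation between derived Hecke operators. Thus derived Hecke eigenvalues are ordinary Hecke eigenvalues over the dual numbers. For $n=1$, this is the power reciprocity law for units. We also show that relations at Iwahori level are stable, up to an explicit error, under a Poisson bracket built from Hilbert symbols. No Galois representation is used, and $k$ need not be a CM field.
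\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The local components of an automorphic representation of $\GL_n$ over a global field $k$ are not independent. Matringe, M\'inguez and S\'echerre \cite{MMS} ask whether this remains so mod $\ell$: does a congruence between Satake parameters at almost all places force a congruence at every finite place prime to $\ell$? They call this \emph{modular rigidity}, and prove it for function fields by means of Whittaker expansions.

For regular algebraic representations over totally real and CM fields, the answer is yes, thanks to the Galois representations of \cite{HLTT,Scholze,Varma}. Hevesi \cite{Hevesi} has since proved the relevant local-global compatibility for torsion classes over CM fields, under some conditions on the field and on the ramified places. Over a general number field, these Galois representations are not known to exist. It is asked in \cite{MMS} whether the assumption on $k$ can be dropped, and whether the argument can be made automorphic.

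We have not been able to settle modular rigidity over general number fields. What we prove is a different constraint between distinct places, which is also predicted by Galois representations. Its proof is automorphic, and it holds for all cohomology classes, torsion or not.

\subsection{}\label{setup}
Let $\ell$ be an odd prime and $N$ be a power of $\ell$. We assume that $k$ is a number field containing the group $\mu_N$ of $N$th roots of unity. It is therefore totally imaginary. We identify $\mu_N$ with $C=\ZZ/N\ZZ$, and write Hilbert symbols $(\cdot,\cdot)_v$ additively. Let $R$ be a commutative $C$-algebra.

Let $S$ be a finite set of finite places containing those above $\ell$. Let $K=\prod_vK_v$ be an open subgroup of $\prod_v\GL_n(\Oo_v)$, with $K_v$ maximal for $v\notin S$ and sufficiently small for $v\mid\ell$ (see \S\ref{global}). Let $H^*$ be the cohomology of the locally symmetric space of level $K$, with coefficients in an $R[K_S]$-module.

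For $v\notin S$ and $1\leqslant i\leqslant n$, the Hecke operator $T_{v,i}$ on $H^*$ is defined by pull-back and push-forward through a parahoric subgroup of type $(i,n-i)$. This subgroup has the character
\[
x\longmapsto(\w_v,\det x_{\leqslant i})_v\in C,
\]
where $\w_v$ is a uniformizer and $x_{\leqslant i}$ is the upper left $i\times i$ block of $x$. Taking the cup product with this character between pull-back and push-forward gives an operator
\[
D_{v,i}:H^j\to H^{j+1}.
\]
This is one of the derived Hecke operators of Venkatesh \cite{Venkatesh}.

Suppose that a system of eigenvalues comes from a Galois representation $\rho$. The reciprocity law of \cite{Venkatesh} suggests that derived Hecke operators are governed by $H^1(k,\mathrm{ad}\rho(1))$. First order deformations of the eigenvalues are governed by $H^1(k,\mathrm{ad}\rho)$. Since $\mu_N\subset k$, these two groups coincide. This leads to a question in which $\rho$ no longer appears.

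\begin{ques}
Does $D_{v,i}$ behave like the differential of $T_{v,i}$?
\end{ques}

\subsection{}
Our main result says that it does (see Theorem \ref{MAIN}).

\begin{theo}\label{intro1}
Let $P$ be a polynomial over $R$ in finitely many variables $X_{v,i}$, with $v\notin S$. If $P(T_{v,i})=0$ on $H^*$, then
\[
\sum_{v,i}\frac{\partial P}{\partial X_{v,i}}(T)\,D_{v,i}=0\qquad\text{on }H^*.
\]
\end{theo}

When $n=1$, take $a\in k^\times\cap K_S$ and write $(a)=\prod_v v^{e_v}$. With trivial coefficients, one has the relation $\prod_vT_{v,1}^{e_v}=1$. Its derivative says that $\sum_ve_v(\w_v,u)_v=0$ for all units $u\in k^\times\cap K$. In other words, the power residue symbol of $u$ modulo $a$ is trivial. Theorem \ref{intro1} is thus a non-Abelian form of the power reciprocity law for units.

The reciprocity law in \cite{Venkatesh} rests on Galois representations and on Taylor--Wiles patching, under hypotheses on the residual representation. Theorem \ref{intro1} needs none of these. On the other hand, it requires $\mu_N\subset k$, so that it does not contain the results of \cite{Venkatesh}. We deduce the following in \S\ref{consequences}.
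\begin{itemize}
\item Any set of places whose Hecke operators generate the Hecke algebra also determines the derived operators at all other places outside $S$.
\item A non-zero derived operator on an eigenclass forces a first order deformation of its eigenvalues.
\end{itemize}

\subsection{}
Our second result concerns the level at which Taylor--Wiles primes are used. Let $Q$ be a finite set of finite places disjoint from $S$, and replace $K_v$ by a pro-$p$ Iwahori subgroup for $v\in Q$. The dominant diagonal matrices $t=(t_{v,i})$ of $\prod_{v\in Q}\GL_n(k_v)$ act on the cohomology $H_Q^*$ at this level. The algebra $A$ of this monoid has the Poisson bracket
\[
\{t,t'\}=2\sum_{v\in Q}\sum_{i=1}^n(t_{v,i},t'_{v,i})_v\cdot tt'.
\]
Let $b$ be the operator of degree $1$ described in \S\ref{ingredients} below.

\begin{theo}\label{intro2}
If $f,g\in A$ annihilate $H^j_Q$, then $\{f,g\}$ maps the kernel of $b$ in $H^j_Q$ into $bH^{j-1}_Q$.
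\end{theo}

Under a vanishing condition, it follows that the tangent space of the Hecke algebra contains its own orthogonal for the sum of the local Hilbert pairings (Corollary \ref{coiso}). This is one half of what Poitou--Tate duality predicts.

\subsection{}\label{ingredients}
Both theorems come from the metaplectic cover. Locally, it splits over a maximal compact subgroup, but the splitting is not preserved by conjugation. The defect is exactly the character which defines the derived Hecke operator (Proposition \ref{defect}).

Globally, the cover splits over the rational points and over $K$. The difference between these two splittings is a cohomology class of degree $1$, the Kubota symbol. If $b$ denotes the cup product with this class, we show that
\[
T_{v,i}\,b-b\,T_{v,i}=2D_{v,i}.
\]
The derived operators at all places are therefore commutators with one and the same operator. Theorem \ref{intro1} follows from the Leibniz rule.

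\subsection{}
The symbol is due to Kubota \cite{Kubota} and Bass--Milnor--Serre \cite{BMS}, and the covers to Moore \cite{Moore} and Matsumoto \cite{Matsumoto}. That the symbol is not invariant under the commensurator is classical; see \cite{KP}. The new point is that this failure computes the derived Hecke action.

Commutators of Hecke operators with characteristic classes are used for moduli spaces of Higgs bundles in \cite{HMMS}. The proof of Theorem \ref{intro2} follows the first step of Gabber's theorem on the integrability of characteristics \cite{Gabber}. Lemma \ref{gelfand} is Gelfand's trick. When $\ell$ is prime to the order of the Weyl group, it also follows from the derived Satake isomorphism of \cite{Venkatesh}.

\section{Local considerations}

Let $G$ be a split connected reductive group over $\ZZ$, with split maximal torus $T$. Fix a Borel subgroup containing $T$, with unipotent radical $U$. Fix also a homomorphism $r:G\to\SL_d$ over $\ZZ$, with $d\geqslant3$, which maps $T$ to diagonal matrices. Let $r_1,\dots,r_d$ be the resulting characters of $T$.

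For $G=\GL_n$, we take the sum of the standard representation, its dual and the trivial representation.

In this section, $F$ is a finite extension of $\mathbb{Q}_p$ containing $\mu_N$, with ring of integers $\Oo$ and uniformizer $\w$.

\subsection{}\label{cover}
By \cite{Moore,Matsumoto}, there is a topological central extension of $\SL_d(F)$ by $C$ with the following properties.
\begin{enumerate}
\item The commutator of lifts of two diagonal matrices $x,y$ is $\sum_j(x_j,y_j)$ (see also \cite[\S8]{Milnor}).
\item It has a continuous splitting over some open subgroup.
\item If $p\neq\ell$, it has a unique continuous splitting over $\SL_d(\Oo)$.
\end{enumerate}
Let $\widetilde G(F)$ be its pull-back by $r$. The commutator of lifts of $t,t'\in T(F)$ is then
\begin{equation}\label{pairing}
\langle t,t'\rangle=\sum_{j=1}^d(r_j(t),r_j(t')).
\end{equation}
For $\GL_n$, this is $2\sum_i(t_i,t_i')$.

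In the rest of this section, we assume that $p\neq\ell$. We write $K=G(\Oo)$, and $s$ for the splitting over $K$ given by (3).

\subsection{}
For a dominant cocharacter $\lambda$ of $T$, put $\w^\lambda=\lambda(\w)$ and
\[
K_\lambda=K\cap\w^\lambda K\w^{-\lambda}.
\]

\begin{lemm}\label{torus}
A continuous homomorphism from $K_\lambda$ to the discrete additive group $R$ is determined by its restriction to $T(\Oo)$.
\end{lemm}

\begin{proof}
Since $R$ is killed by a power of $\ell$, such a homomorphism is trivial on pro-$p$ subgroups. It thus factors through the image of $K_\lambda$ in the points of $G$ over the residue field.

This image contains a Borel subgroup, so it is a parabolic subgroup. It is therefore generated by the image of $T(\Oo)$ and by root subgroups, and the latter are $p$-groups.
\end{proof}

Let $g\in G(F)$ have a lift $\tilde g$. On $K\cap gKg^{-1}$, there is a second splitting
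\[
s^g(x)=\tilde g\,s(g^{-1}xg)\,\tilde g^{-1},
\]
which does not depend on the lift. It differs from $s$ by a continuous homomorphism to $C$. When $g=\w^\lambda$, we denote this homomorphism by $\alpha_\lambda$, so that $s^g=s\alpha_\lambda$.

\begin{prop}\label{defect}
The character $\alpha_\lambda$ is the unique continuous homomorphism $K_\lambda\to C$ such that $\alpha_\lambda(t)=\langle\w^\lambda,t\rangle$ for all $t\in T(\Oo)$.

If $G=\GL_n$ and $\lambda=(1,\dots,1,0,\dots,0)$, with $i$ entries equal to $1$, then $\alpha_\lambda(x)=2(\w,\det x_{\leqslant i})$.
\end{prop}

\begin{proof}
An element $t\in T(\Oo)$ commutes with $g=\w^\lambda$. Thus $\alpha_\lambda(t)$ is the commutator of $\tilde g$ and $s(t)$, which is given by \eqref{pairing}. Uniqueness is Lemma \ref{torus}.

In the last case, $K_\lambda$ consists of the matrices in $K$ which are block lower triangular mod $\w$. The symbol $(\w,u)$ of a unit $u$ only depends on $u$ mod $\w$. The given formula therefore defines a continuous homomorphism, and it has the required restriction to $T(\Oo)$.
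\end{proof}

\subsection{}\label{derived}
We recall the derived Hecke algebra from \cite[\S2]{Venkatesh}. For $x,y\in G(F)/K$, let $G_{xy}$ be their common stabilizer. An element of $\Hh^j$ is a $G(F)$-equivariant assignment
\[
(x,y)\longmapsto h(x,y)\in H^j(G_{xy},R),
\]
supported on finitely many orbits, where cohomology is continuous. The product is
\begin{equation}\label{convolution}
(h_1h_2)(x,z)=\sum_{y}\mathrm{cores}_{G_{xyz}}^{G_{xz}}\big(h_1(x,y)\cup h_2(y,z)\big),
\end{equation}
where $y$ runs over the orbits of $G_{xz}$ on $G(F)/K$.

Let $o$ be the base point. By the Cartan decomposition, the pairs $(o,\w^\lambda o)$ with $\lambda$ dominant represent the orbits, and their stabilizers are the groups $K_\lambda$. Let $T_\lambda\in\Hh^0$ and $D_\lambda\in\Hh^1$ be supported on the orbit of $(o,\w^\lambda o)$, with values $1$ and $\alpha_\lambda$ there. The $T_\lambda$ form a basis of the commutative algebra $\Hh^0$.

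\begin{lemm}\label{gelfand}
Every element of $\Hh^0$ commutes with every element of $\Hh^1$.
\end{lemm}

\begin{proof}
Let $\theta$ be a Chevalley involution of $G$ over $\ZZ$, acting on $T$ by inversion. It preserves $K$, so it acts on $G(F)/K$. Put
\[
h^\dagger(x,y)=\theta^*h(\theta y,\theta x).
\]
By \eqref{convolution}, one has $(h_1h_2)^\dagger=h_2^\dagger h_1^\dagger$ whenever one of the two factors has degree $0$.

If $(x,y)=(o,\w^\lambda o)$, then $(\theta y,\theta x)=\w^{-\lambda}\cdot(x,y)$. Hence $h^\dagger=h$ for $h\in\Hh^0$. For $h\in\Hh^1$ and $t\in T(\Oo)$, we get
\[
h^\dagger(x,y)(t)=h(x,y)(t^{-1}),
\]
so that $h^\dagger=-h$ by Lemma \ref{torus}. For $h_1\in\Hh^0$ and $h_2\in\Hh^1$, it follows that $-h_1h_2=(h_1h_2)^\dagger=-h_2h_1$.
\end{proof}

\subsection{}
Let $I\subset K$ be the pro-$p$ Iwahori subgroup containing $U(\Oo)$. Let $T^+$ be the monoid of all $t\in T(F)$ such that $tU(\Oo)t^{-1}\subseteq U(\Oo)$. It generates $T(F)$ as a group.

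Suppose that $\widetilde G(F)$ acts on a module. For a lift $\tilde t$ of $t\in T^+$, put
\[
U_{\tilde t}=\sum_{u\in U(\Oo)/tU(\Oo)t^{-1}}s(u)\,\tilde t .
\]

\begin{lemm}\label{iwahori}
The operator $U_{\tilde t}$ is well defined on the $s(I)$-invariant vectors and preserves them. On these vectors, one has $U_{\tilde t}U_{\tilde t'}=U_{\tilde t\tilde t'}$.
\end{lemm}

\begin{proof}
The splittings $s$ and $s^t$ agree on $I\cap tIt^{-1}$, because this group is pro-$p$. The usual decomposition $ItI=\coprod_uutI$ therefore lifts to
\[
s(I)\,\tilde t\,s(I)=\coprod_us(u)\,\tilde t\,s(I),
\]
which proves the first assertion.

For the same reason, $\tilde t\,s(u')=s(tu't^{-1})\,\tilde t$ for all $u'\in U(\Oo)$. The products $u\cdot tu't^{-1}$ run over a set of representatives for $U(\Oo)/tt'U(\Oo)(tt')^{-1}$. This proves the second assertion.
\end{proof}

\section{Global considerations}

\subsection{}\label{global}
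Let $k$ and $S$ be as in \S\ref{setup}, and let $\AA$ be the ring of finite ad\`eles of $k$. Form the restricted product of the groups $\widetilde G(k_v)$, and push it out along the sum map $\bigoplus_vC\to C$. We obtain a central extension $\widetilde G(\AA)$ of $G(\AA)$ by $C$.

Since $k$ has no real place, the product formula for Hilbert symbols shows that this extension splits over $G(k)$ \cite{Moore,Matsumoto}. We fix such a splitting.

From now on, $K=\prod_vK_v$ is an open subgroup of $\prod_vG(\Oo_v)$, with $K_v=G(\Oo_v)$ for $v\notin S$. For $v\mid\ell$, we take $K_v$ small enough for $\widetilde G(k_v)$ to have a continuous splitting over it. We get a continuous splitting $s$ of $\widetilde G(\AA)$ over $K$.

\subsection{}
Let $M$ be an $R[K_S]$-module, on which $K$ acts through $K_S$. For an open subgroup $K'\subseteq K$, let $\Ff(K')$ be the module of all functions $\phi:G(\AA)\to M$ such that
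\[
\phi(xy)=y^{-1}\phi(x)\qquad\text{for all }x\in G(\AA),\ y\in K'.
\]
The group $G(k)$ acts on it by left translation, and we put
\[
H^*(K')=H^*(G(k),\Ff(K')).
\]
By Shapiro's lemma, this is the sum of the cohomology groups of the arithmetic subgroups attached to the finitely many elements of $G(k)\backslash G(\AA)/K'$. It is the cohomology of the locally symmetric space, viewed as an orbifold. If $M$ is finite, it is finite in each degree. We write $H^*=H^*(K)$.

Let $Y_{K'}=G(\AA)/K'$. A $G(k)$-equivariant $C$-torsor $\Ee$ over this set has a class
\[
[\Ee]\in H^1(G(k),\mathrm{Map}(Y_{K'},C)),
\]
which acts on $H^*(K')$ by cup product. The class of a sum of torsors is the sum of their classes. We use two kinds of torsors.
\begin{itemize}
\item A continuous homomorphism $\alpha:K'\to C$ gives $\Ee_\alpha=(G(\AA)\times C)/K'$, where $(x,z)\cdot y=(xy,z+\alpha(y))$.
\item A continuous splitting $s'$ over $K'$ gives $\Ee_{s'}=\widetilde G(\AA)/s'(K')$. Here $G(k)$ acts through its own splitting.
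\end{itemize}
Let $\tilde x$ be a lift of $x$. The map $(\tilde x,(x,z))\mapsto\tilde xz$ identifies $\Ee_{s'}+\Ee_\alpha$ with $\Ee_{s'\alpha}$. Hence
\begin{equation}\label{baer}
[\Ee_{s'\alpha}]=[\Ee_{s'}]+[\Ee_\alpha].
\end{equation}

The \emph{Kubota class} is $\kappa=[\Ee_s]$. We denote by $b$ the cup product with $\kappa$ on the left. As $N$ is odd, we have $\kappa\cup\kappa=0$, and so $b^2=0$.

\subsection{}
Let $v\notin S$, let $\lambda$ be dominant, and put $g=\w_v^\lambda$ and $K'=K\cap gKg^{-1}$. There are two equivariant maps $p_1,p_2:Y_{K'}\to Y_K$, given by $x\mapsto x$ and $x\mapsto xg$. The elements $T_\lambda$ and $D_\lambda$ of \S\ref{derived} act on $H^*$ by
\[
T_{v,\lambda}\,c=p_{1*}p_2^*c,\qquad
D_{v,\lambda}\,c=p_{1*}\big([\Ee_{\alpha_\lambda}]\cup p_2^*c\big).
\]
These formulas are part of an action of the derived Hecke algebra at $v$, and the actions at distinct places commute in the graded sense \cite[\S2]{Venkatesh}. By Lemma \ref{gelfand}, every $D_{v,\lambda}$ therefore commutes with every $T_{v',\lambda'}$.

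\begin{theo}\label{commutator}
For all $v\notin S$ and all dominant $\lambda$, one has
\[
T_{v,\lambda}\,b-b\,T_{v,\lambda}=D_{v,\lambda}.
\]
\end{theo}

\begin{proof}
The torsor $p_1^*\Ee_s$ is $\widetilde G(\AA)/s(K')$. Right multiplication by a lift $\tilde g$ of $g$ commutes with $G(k)$ and with $C$. It identifies $\widetilde G(\AA)/s^g(K')$ with $p_2^*\Ee_s$. Since $s^g=s\alpha_\lambda$ on $K'$, formula \eqref{baer} gives
\[
p_2^*\kappa=p_1^*\kappa+[\Ee_{\alpha_\lambda}].
\]
For $c\in H^*$, the projection formula then yields
\[
T_{v,\lambda}(\kappa\cup c)
=p_{1*}\big(p_1^*\kappa\cup p_2^*c\big)+p_{1*}\big([\Ee_{\alpha_\lambda}]\cup p_2^*c\big)
=\kappa\cup T_{v,\lambda}c+D_{v,\lambda}c.\qedhere
\]
\end{proof}

\subsection{}\label{deformation}
Let $Q$ be a finite set of finite places disjoint from $S$. Let $K_Q$ be obtained from $K$ by replacing $K_v$ with $I_v$ for $v\in Q$, and put $H^*_Q=H^*(K_Q)$.

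Write $T_Q=\prod_{v\in Q}T(k_v)$ and $T_Q^+=\prod_{v\in Q}T_v^+$. Let $\langle\cdot,\cdot\rangle$ be the sum over $v\in Q$ of the pairings \eqref{pairing}. The monoid algebra $A=R[T_Q^+]$ acts on $\Ff(K_Q)$ by the double coset operators. Define a bilinear bracket on $A$ by
\[
\{t,t'\}=\langle t,t'\rangle\,tt'.
\]

Let $h$ be a variable with $h^2=0$. Let $\widetilde\Ff$ be the module of all functions $\phi:\widetilde G(\AA)\to M[h]$ such that
\[
\phi(x\,z\,s(y))=(1+zh)\,y^{-1}\phi(x)\qquad\text{for all }z\in C,\ y\in K_Q.
\]
Reduction mod $h$ and multiplication by $h$ give an exact sequence of $G(k)$-modules
\[
0\to\Ff(K_Q)\to\widetilde\Ff\to\Ff(K_Q)\to0.
\]
Indeed, a set-theoretic section of the torsor $\Ee_s$ over $Y_{K_Q}$ identifies $\widetilde\Ff$ with $\Ff(K_Q)[h]$. Under this identification, the action of $G(k)$ is the usual one multiplied by $1\pm h\beta$, where $\beta$ is the cocycle representing $\kappa$ which is attached to the section. The connecting map is therefore $\pm b$.

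Writing $\widetilde H^*=H^*(G(k),\widetilde\Ff)$, we get an exact sequence
\begin{equation}\label{les}
H_Q^{j-1}\xrightarrow{\ b\ }H_Q^j\xrightarrow{\ \iota\ }\widetilde H^j\xrightarrow{\ \pi\ }H_Q^j\xrightarrow{\ b\ }H_Q^{j+1},
\end{equation}
in which $\iota\pi$ is multiplication by $h$.

Choose a lift $\tilde t$ of each $t\in T^+_Q$. For $f=\sum_tf_t\,t$ in $A$, put $\tilde f=\sum_tf_tU_{\tilde t}$. By Lemma \ref{iwahori}, this operator acts on $\widetilde\Ff$ and commutes with $G(k)$. It induces $f$ on both copies of $\Ff(K_Q)$. In particular, $b$ commutes with $A$.

\begin{prop}\label{heisenberg}
For $f,g\in A$, one has $\tilde f\tilde g-\tilde g\tilde f=\iota\circ\{f,g\}\circ\pi$ on $\widetilde H^*$.
\end{prop}

\begin{proof}
By bilinearity, we may assume that $f=t$ and $g=t'$ lie in $T_Q^+$. Then $\tilde t\tilde t'$ is the product of $\tilde t'\tilde t$ by the central element $z=\langle t,t'\rangle$, and $z$ acts on $\widetilde\Ff$ by $1+zh$. Lemma \ref{iwahori} gives
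\[
U_{\tilde t}U_{\tilde t'}-U_{\tilde t'}U_{\tilde t}=zh\,U_{\tilde t'\tilde t}.
\]
Finally, $U_{\tilde t'\tilde t}$ reduces mod $h$ to the action of $tt'$.
\end{proof}

\section{Modular reciprocity}

\subsection{}
Let $\TT$ be the $R$-algebra of endomorphisms of $H^*$ generated by the $T_{v,\lambda}$ for $v\notin S$. Let $\widetilde\TT$ be the graded algebra generated by $\TT$ and the $D_{v,\lambda}$. Write $\Omega^*_{\TT/R}$ for the exterior algebra of the module of K\"ahler differentials of $\TT$.

\begin{theo}\label{MAIN}
There is a unique homomorphism of graded $\TT$-algebras
\[
\Omega^*_{\TT/R}\longrightarrow\widetilde\TT
\]
which maps $dT_{v,\lambda}$ to $D_{v,\lambda}$ for all $v\notin S$ and all dominant $\lambda$. It is surjective.
\end{theo}

\begin{proof}
For $x\in\TT$, put $\partial x=xb-bx$. This depends only on the endomorphism $x$ of $H^*$, and not on its expression in terms of Hecke operators. The map $\partial$ is $R$-linear and satisfies
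\[
\partial(xy)=(\partial x)y+x(\partial y).
\]
By Theorem \ref{commutator}, it maps $T_{v,\lambda}$ to $D_{v,\lambda}$. It thus takes values in the degree $1$ part $\widetilde\TT^1$ of $\widetilde\TT$, whose elements commute with $\TT$. So $\partial$ is a derivation of $\TT$ into the $\TT$-module $\widetilde\TT^1$. It defines a $\TT$-linear map $\Omega^1_{\TT/R}\to\widetilde\TT^1$.

It remains to see that the operators $\partial x$ anticommute. Put $D=\partial x$. Since $b^2=0$, we have $Db+bD=0$. For $y\in\TT$, using this and $Dy=yD$, we get
\[
D\,\partial y+\partial y\,D=D(yb-by)+(yb-by)D=y(Db+bD)=0.
\]
As $2$ is invertible in $R$, our map extends to the exterior algebra. Uniqueness and surjectivity are clear.
\end{proof}

For $G=\GL_n$, Proposition \ref{defect} shows that the theorem maps $dT_{v,i}$ to $2D_{v,i}$. Theorem \ref{intro1} follows by applying $d$ to the relation $P(T_{v,i})=0$.

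\subsection{}\label{consequences}
The first consequence transfers rigidity from Hecke operators to derived ones.

\begin{coro}
Let $\Sigma$ be a set of finite places outside $S$, and let $w\notin S$. Suppose that $T_{w,\lambda}$ belongs to the subalgebra of $\TT$ generated by the Hecke operators at places of $\Sigma$. Then $D_{w,\lambda}$ is a $\TT$-linear combination of the $D_{v,\lambda'}$ with $v\in\Sigma$.

Moreover, if $T_{v,\lambda}=T_{w,\lambda}$ in $\TT$ for two places $v,w\notin S$, then $D_{v,\lambda}=D_{w,\lambda}$.
\end{coro}

\begin{proof}
Apply the derivation $\partial$ to the given relation.
\end{proof}

\begin{rema}
Suppose that $G=\GL_n$ and that $\TT$ is finite. Assume that, as expected, the $T_{v,i}$ are given by a continuous $\TT$-valued Galois determinant. Then they only depend on the Frobenius class of $v$ in a fixed finite Galois extension of $k$. By the corollary, so do the $D_{v,i}$. This step requires no patching and no assumption on the residual representation.
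\end{rema}

We now assume that $R=\FF$ is a finite field of characteristic $\ell$ and that $M$ is finite-dimensional. Let $\chi:\TT\to\FF$ be a homomorphism with kernel $\m$, and let $\e^2=0$.

\begin{coro}
Let $c\in H^j$ be a non-zero eigenclass with eigenvalues $\chi$.
\begin{enumerate}
\item For any linear form $\xi$ on $H^{j+1}$, there is an $\FF$-algebra homomorphism $\TT\to\FF[\e]$ such that
\[
T_{v,\lambda}\longmapsto\chi(T_{v,\lambda})+\e\,\xi(D_{v,\lambda}c).
\]
\item The span of the classes $D_{v,\lambda}c$ has dimension at most $\dim\m/\m^2$.
\item If $D_{v,\lambda}c\neq0$, then $T_{v,\lambda}$ is not semisimple on $H^{j+1}$.
\end{enumerate}
\end{coro}

\begin{proof}
For $x\in\TT$, the class $(\partial x)c$ is again killed by $\m$, since $\partial x$ commutes with $\TT$. The map $x\mapsto(\partial x)c$ is thus a derivation of $\TT$ into a module on which $\TT$ acts through $\chi$. This gives (1). It also shows that this map vanishes on $\FF+\m^2$, which gives (2).

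For (3), put $y=T_{v,\lambda}-\chi(T_{v,\lambda})$. Theorem \ref{commutator} gives $y(bc)=D_{v,\lambda}c$, which is non-zero and is killed by $y$.
\end{proof}

\subsection{}
We turn to the level $K_Q$ of \S\ref{deformation}, with $R$ and $M$ arbitrary. The next result contains Theorem \ref{intro2}.

\begin{theo}\label{POISSON}
Let $f,g\in A$ annihilate $H^j_Q$, and let $c\in H^j_Q$ satisfy $bc=0$. Then $\{f,g\}c\in bH_Q^{j-1}$.
\end{theo}

\begin{proof}
By \eqref{les}, we have $c=\pi(\tilde c)$ for some $\tilde c\in\widetilde H^j$. Since $\pi(\tilde g\tilde c)=gc=0$, there is a $c'\in H^j_Q$ such that $\tilde g\tilde c=\iota(c')$. Hence
\[
\tilde f\tilde g\tilde c=\iota(fc')=0.
\]
Likewise, $\tilde g\tilde f\tilde c=0$. Proposition \ref{heisenberg} now gives $\iota(\{f,g\}c)=0$, and the kernel of $\iota$ is $bH_Q^{j-1}$.
\end{proof}

\subsection{}
Assume again that $R=\FF$ is a finite field and that $M$ is finite-dimensional. Let $\chi:T_Q\to\FF^\times$ be a character, and let $\n$ be the corresponding maximal ideal of $A$. The space $V=T_Q\otimes_\ZZ\FF$ carries the alternating form $\langle\cdot,\cdot\rangle$.

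For $f=\sum_tf_t\,t$ in $A$, put
\[
df=\sum_tt\otimes f_t\chi(t)\in V.
\]
One has $d(fg)=\chi(f)\,dg+\chi(g)\,df$ and $\chi(\{f,g\})=\langle df,dg\rangle$.

Let $J$ be the annihilator of the localization $(H^j_Q)_\n$, which we assume to be non-zero. A linear form $\xi$ on $V$ defines a homomorphism $A\to\FF[\e]$ by $t\mapsto\chi(t)(1+\e\,\xi(t))$. It kills $J$ if and only if $\xi$ vanishes on $dJ$. The tangent space of $A/J$ at $\n$ is therefore the annihilator of $dJ$ in the dual of $V$.

\begin{coro}\label{coiso}
Suppose that $(H_Q^{j-1})_\n=0$, and that $b$ is not injective on $(H^j_Q)_\n$. Then $dJ$ is a totally isotropic subspace of $V$.

If $G=\GL_n$, the tangent space of $A/J$ at $\n$ contains its own orthogonal, and has dimension at least $n|Q|$.
\end{coro}

\begin{proof}
Since $b$ commutes with $A$, there is a non-zero $c\in H_Q^j$ killed by both $\n$ and $b$. Choose $e\in A$ which acts on the finite module $H_Q^{j-1}\oplus H_Q^j$ as the projector onto its localization at $\n$. Then $\chi(e)=1$.

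Let $f,g\in J$. The elements $ef$ and $eg$ annihilate all of $H^j_Q$. As $\chi(f)=\chi(g)=0$, we have $d(ef)=df$ and $d(eg)=dg$. Theorem \ref{POISSON} gives
\[
\langle df,dg\rangle\,c=\{ef,eg\}\,c\in bH_Q^{j-1}.
\]
Now apply $e$, which fixes $c$, commutes with $b$ and kills $H_Q^{j-1}$. We obtain $\langle df,dg\rangle=0$.

For $\GL_n$, the space $V$ is the sum over $v\in Q$ of $n$ copies of the plane $k_v^\times\otimes\FF$. The Hilbert symbol is non-degenerate on each of these planes. So $V$ is a symplectic space of dimension $2n|Q|$, and the last assertion follows.
\end{proof}

\begin{rema}
The first hypothesis of Corollary \ref{coiso} holds in the lowest degree in which $\n$ occurs. The second one holds, for instance, when $(H_Q^{j+1})_\n$ has smaller dimension than $(H_Q^j)_\n$. We do not know whether it can be removed. Theorems \ref{MAIN} and \ref{POISSON} do not depend on it.
\end{rema}

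\begin{thebibliography}{99}

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geqslant3)$ and $\mathrm{Sp}_{2n}$ $(n\geqslant2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{Gabber} O.~Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981), 445--468.

\bibitem{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016), Paper 37.

\bibitem{HMMS} T.~Hausel, A.~Mellit, A.~Minets and O.~Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, preprint, 2022.

\bibitem{Hevesi} B.~Hevesi, \emph{Local-global compatibility at $p\neq\ell$ for torsion automorphic forms}, arXiv:2606.31698.

\bibitem{KP} D.~Kazhdan and S.~J.~Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984), 35--142.

\bibitem{Kubota} T.~Kubota, \emph{Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. reine angew. Math. 222 (1966), 55--57.

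\bibitem{MMS} N.~Matringe, A.~M\'inguez and V.~S\'echerre, \emph{On modular rigidity for $\GL_n$}, preprint, 2024.

\bibitem{Matsumoto} H.~Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 1--62.

\bibitem{Milnor} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton, 1971.

\bibitem{Moore} C.~C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968), 5--70.

\bibitem{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015), 945--1066.

\bibitem{Varma} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\neq p$}, Forum Math. Sigma 12 (2024).

\bibitem{Venkatesh} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019), e7.

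\end{thebibliography}

\end{document}
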